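\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\ad}{\mathrm{ad}^{0}\overline{\rho}}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\begin{document}

\title{Non-minimal modularity lifting for GL$_2$ over an arbitrary number field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Assuming the existence of Galois representations, we prove integral $R=\mathbf{T}$ theorems at non-minimal level over any number field. They hold for all $p$ outside a finite set which depends only on the field and the minimal level. Ihara's lemma is not assumed. If the Galois representations exist over the Hecke algebra of the chain complex, no vanishing conjecture is needed either. The proof patches toric cycles.
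\end{abstract}

\section{Introduction}

Let $F$ be a number field of degree $d$ with $r$ complex places, and put $s=d-r$. Calegari and Geraghty \cite{CG} and Hansen \cite{Han} extended the Taylor-Wiles method \cite{TW} to $\GL_2$ over $F$. Hansen's theorem identifies a minimal deformation ring with a Hecke algebra, torsion included. It rests on two conjectures: that Galois representations exist, and that non-Eisenstein cohomology vanishes outside the degrees $[s,d]$. At non-minimal level, the methods of \cite{CG,ACC} lose control of torsion or of nilpotents. Iyengar, Khare and Manning \cite{IKM} obtained the integral statement at the price of a third conjecture, Ihara's lemma in degree $s$. That lemma follows from the congruence subgroup property when $s=1$ (see \cite{Cal}), and cases of it are known for totally real fields \cite{Dim}.

In this paper we remove the third conjecture for all but finitely many $p$. We also remove the second, if the first is assumed for complexes. The exceptional set of $p$ does not depend on the primes added to the level.

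Let $k$ be a finite field whose characteristic $p\geq5$ is unramified in $F$, let $\cO=W(k)$, and let $\epsilon$ be the cyclotomic character. Let $\rb:G_F\to\GL_2(k)$ be continuous, with all eigenvalues in $k$ and with prime-to-$p$ conductor $\fn$. Write $\psi$ for the Teichm\"uller lift of $\overline{\epsilon}^{-1}\det\rb$. We assume throughout:
\begin{itemize}
\item $\rb$ is finite flat and $\psi$ is unramified at each $v|p$;
\item $\rb$ is odd at each real place;
\item $\rb$ stays absolutely irreducible over $F(\zeta_p)$;
\item for each $v|\fn$, either $\rb^{I_v}\neq0$ or $H^0(F_v,\ad(1))=0$.
\end{itemize}
The last condition excludes the vexing primes.

Let $\Sigma$ be any finite set of primes not dividing $p\fn$. Let $R_\Sigma$ be the ring of deformations of $\rb$ with determinant $\epsilon\psi$ which are finite flat above $p$, arbitrary at $\Sigma$, and minimally ramified elsewhere. Let $H_\Sigma$ be the homology in degree $s$ (equivalently, the cohomology in degree $d$) of level $\fn\prod_{v\in\Sigma}v^2$ and central character $\psi$, localized at the ideal $\fm$ of $\rb$. Let $\mathbf{T}_\Sigma$ be the Hecke algebra of the localized homology in all degrees. Precise definitions are in \S3.1. We suppose that $\fm$ occurs in the homology of level $\fn$, and we abbreviate $H=H_\emptyset$.

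Write $(\mathrm{V}_\Sigma)$ for the assertion that the localized mod $p$ homology of level $\fn\prod_{v\in\Sigma}v^2$ vanishes outside $[s,d]$. The existence conjecture comes in two forms. Conjecture 3.1.1 asks for Galois representations over the Hecke algebra of the homology, as in \cite{Han,IKM}. Conjecture 3.1.2 asks for them over the Hecke algebra of the complex, in the derived category of Hecke modules; it asserts no vanishing. Either gives a surjection $\phi_\Sigma:R_\Sigma\twoheadrightarrow\mathbf{T}_\Sigma$. Our hypothesis is
\begin{description}
\item[$(\mathrm{E}_\Sigma)$] \emph{Either Conjecture 3.1.2 holds, or Conjecture 3.1.1 and $(\mathrm{V}_\Sigma)$ hold.}
\end{description}

\textbf{Theorem 1.1.} \emph{There is an integer $B\geq1$, depending only on $F$ and $\fn$, with the following property. Let $p\nmid B$, let $\Sigma$ be arbitrary, and assume $(\mathrm{E}_\Sigma)$. Then $\phi_\Sigma:R_\Sigma\to\mathbf{T}_\Sigma$ is an isomorphism, and $H_\Sigma$ has a nonzero free direct summand over $R_\Sigma$.}

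This is the conclusion of \cite{IKM}. Although the minimal homology is torsion-free for $p\nmid B$, the primes of $\Sigma$ may be chosen after $p$, so $\mathbf{T}_\Sigma$ is allowed any amount of torsion.

\textbf{Corollary 1.2.} \emph{Let $E/F$ be an elliptic curve without potential complex multiplication, whose Hecke eigenvalues occur in the rational homology of level equal to its conductor. For all but finitely many $p$, Conjecture 3.1.2 for $E[p]$ implies that every lift of $E[p]$ to an Artinian local $\cO$-algebra, finite flat above $p$ and of determinant $\epsilon$, arises from some $\mathbf{T}_\Sigma$.}

The integer $B$ is governed by modular symbols. The orbits of the diagonal torus are cycles of dimension $s$. Let $Z\subset H$ be the span of their classes. We will see that $H/Z$ is always finite, and is zero for $p\nmid B$. The next theorem applies to the exceptional primes as well.

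\textbf{Theorem 1.3.} \emph{Assume $(\mathrm{E}_\Sigma)$ and $(\mathrm{V}_\emptyset)$, and suppose $H[1/p]\neq0$. If $a\in R_\emptyset$ annihilates $H/Z$, then some lift of $a^2$ to $R_\Sigma$ annihilates $\ker\phi_\Sigma$. If $Z=H$, then $\phi_\Sigma$ is an isomorphism and $R_\Sigma^\mu$ is a direct summand of $H_\Sigma$, where $\mu\geq1$ is the rank of the free $R_\emptyset$-module $H$.}

Here is an outline of the proof. There is a degeneracy map $\xi:H_\Sigma\to H$, and Ihara's lemma predicts that it is onto. We show, with no conjecture, that the Hecke module generated by its image contains $Z$ (Theorem 3.2.2). A toric cycle lifts to higher level, but $\xi$ returns it multiplied by Euler factors. These can be removed by an argument with Kummer theory and the Chebotarev theorem.

The cycles also lift to Taylor-Wiles level, once the Taylor-Wiles primes are chosen so that all global units are local $p^N$-th powers. So they survive in the patched complex $C_\infty$, about whose amplitude we know nothing. By Poincar\'e duality, each patched cycle $y$ defines a map $\lambda_y$ from $C_\infty$ to the patched deformation ring. We compute $\lambda_y(x)$ on the unramified component (Theorem 2.1.1). The congruence ideal of that component cancels against $\xi\xi^\dagger$, where $\xi^\dagger$ is the adjoint, and what remains is the perfect pairing of $\xi x$ and $\xi y$ at minimal level. A unit value splits off a free summand.

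One expects that $\phi_\Sigma$ is an isomorphism and $H_\Sigma$ is free for every $p$. We do not prove this. We do not know that $Z=H$ when $p|B$, except for $s=1$, where geodesics between cusps span the homology. We also say nothing about the complement of the free summand (see \cite{IKM2}), or about the cases of \cite{Han} in which $p=3$, $\rb$ is not flat, or $H$ is finite.

\subsection*{Acknowledgments}

The patching of complexes comes from \cite{CG,Han}. The idea of patching Poincar\'e duality to find a free summand at non-minimal level comes from \cite{IKM}; Theorem 2.1.1 replaces their numerical criterion, which needs a depth hypothesis. The map $\xi$ and the calculation of $\xi\xi^\dagger$ go back to Wiles \cite{Wil} and Diamond \cite{Dia}. The cycles are those of \cite{Hid,BSW}. The use of an auxiliary $S$-unit in Lemma 3.2.1 is modelled on Serre's work on the congruence subgroup problem \cite{Ser}.

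\section{Commutative algebra}

Complexes are indexed homologically. We use two known facts. First, an endomorphism of a complex with homology in $n$ degrees, which is zero on homology, has $n$-th power zero in the derived category; the same holds for a product of $n$ such endomorphisms \cite[\S2]{KT}. Second, over a regular local ring, a complex of finite free modules in degrees $[0,c]$ whose homology is supported in codimension $\geq c$ is a resolution of its $H_0$ \cite[Theorem 2.1.1]{Han}.

\subsection{Functionals attached to cycles}

Let $P$ be a regular local ring, and let $I\subset I^0$ be ideals generated by regular sequences of the same length $c$. Put $A=P/I$ and $A^0=P/I^0$, and assume $A^0$ is a domain. Set $D=\RHom_P(-,P)[c]$. The Koszul resolutions give $DA\simeq A$ and $DA^0\simeq A^0$. Since $DA^0=\mathrm{Hom}_A(A^0,DA)$, the dual of the projection $A\to A^0$ maps $A^0$ isomorphically onto the annihilator of $I^0$ in $A$.

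A \emph{congruence element} for $A\to A^0$ is a generator $\eta$ of the image of this annihilator in $A^0$. Given $\eta$, we scale the isomorphism $DA^0\simeq A^0$ so that the composite $A^0\to A\to A^0$ is multiplication by $\eta$.

\textbf{Theorem 2.1.1.} \emph{Let $C$ be a perfect complex over $P$ and $M$ a finite free $A^0$-module. Let $\xi:C\to M$, $\xi^\dagger:M\to C$, $\iota:C\to DC$ and $\iota^0:M\xrightarrow{\sim}DM$ be maps in $\mathbf{D}(P)$, and let $\langle\,,\rangle$ be the perfect $A^0$-valued pairing on $M$ defined by $\iota^0$. Assume:}
\begin{description}
\item[i.] \emph{Every element of $I$ acts as zero on $C$ in $\mathbf{D}(P)$.}
\item[ii.] \emph{$\iota\circ\xi^\dagger=D\xi\circ\iota^0$, and $\xi\xi^\dagger=\eta$ with $\eta\neq0$.}
\item[iii.] \emph{$\xi$ becomes an isomorphism after localization at $I^0$.}
\end{description}
\emph{Then for each $y\in H_0(C)$ there is a map $\lambda_y:C\to A$ in $\mathbf{D}(P)$ such that}
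\[
\lambda_y(x)\bmod I^0=\langle\xi x,\xi y\rangle\qquad\text{for all }x\in H_0(C).
\]

\emph{Proof.} Let $f_1,\dots,f_c$ be a regular sequence generating $I$, and put $A_j=P/(f_1,\dots,f_j)$. The sequence
\[
\mathrm{Hom}_{\mathbf{D}(P)}(A_j,C)\to\mathrm{Hom}_{\mathbf{D}(P)}(A_{j-1},C)\xrightarrow{f_j}\mathrm{Hom}_{\mathbf{D}(P)}(A_{j-1},C)
\]
is exact, and its second arrow is zero by i. So $y:P\to C$ extends to $\tilde y:A\to C$. Put $\lambda_y=D\tilde y\circ\iota$. By ii, $\lambda_y\xi^\dagger=D(\xi\tilde y)\circ\iota^0$. The map $\xi\tilde y:A\to M$ is a map of modules, so it factors through $A^0$. Hence for $m\in M$,
\[
\lambda_y(\xi^\dagger m)\bmod I^0=\eta\langle m,\xi y\rangle=\langle\xi\xi^\dagger m,\xi y\rangle.
\]
This is the desired formula for $x\in\xi^\dagger M$. By ii and iii, $H_0(C)/\xi^\dagger M$ vanishes after localization at $I^0$, so it has no nonzero map to the domain $A^0$. The formula therefore holds for all $x$. $\square$

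\subsection{A patching theorem for cycles}

Rings in this subsection are complete local Noetherian $\cO$-algebras with residue field $k$. Fix the following data:
\begin{itemize}
\item a power series ring $P$ over $\cO$, an ideal $\fa$, and quotients $P_N=P/\mathfrak{b}_N$ for $N\geq1$, with $\mathfrak{b}_N\subset\fa\cap\fm_P^N$;
\item a surjection $R_\infty\to R^0_\infty$ from a complete intersection to a regular ring, both of dimension $\dim P-c$, with congruence element $\eta\neq0$;
\item a surjection $R\to R^0$ and an element $a\in R^0$;
\item finitely generated graded modules $L_*$ over $R$ and $L^0_*$ over $R^0$, and an $R$-linear map $\xi:L_*\to L^0_*$ which is an isomorphism at some prime $\mathfrak{q}\in\mathrm{Spec}\,R^0\subset\mathrm{Spec}\,R$.
\end{itemize}

\textbf{Theorem 2.2.1.} \emph{Suppose that for each $N$ we are given surjections $i_N:P\to R_\infty$ and $\phi_N:R_\infty\to R$, such that $\phi_Ni_N(\fa)=0$ and $\phi_N$ induces a map $R^0_\infty\to R^0$. Suppose also given maps $\xi_N:C_N\to C^0_N$ and $\xi_N^\dagger:C^0_N\to C_N$ of perfect complexes over $P_N$, subject to these conditions:}
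\begin{description}
\item[i.] \emph{The dimensions of $H_n(C_N\otimes^{\mathbf{L}}k)$ and $H_n(C^0_N\otimes^{\mathbf{L}}k)$ are bounded, and are zero for $n$ outside a fixed finite interval. For $C_N^0$ the interval is $[0,c]$.}
\item[ii.] \emph{The kernel of $P\to R^0_\infty$ kills $H_*(C^0_N)$. Moreover, either $\ker i_N$ acts as zero on $C_N$ in $\mathbf{D}(P_N)$, or it kills $H_*(C_N)$ and the interval for $C_N$ is $[0,c]$.}
\item[iii.] \emph{With $D=\RHom_{P_N}(-,P_N)[c]$, there are isomorphisms $\iota_N:C_N\to DC_N$ and $\iota^0_N:C^0_N\to DC^0_N$ with $\iota_N\xi_N^\dagger=D\xi_N\circ\iota_N^0$. The map $\xi_N\xi_N^\dagger$ acts as $\eta$ on $H_0(C^0_N)$.}
\item[iv.] \emph{The map induced on homology by $\xi_N\otimes^{\mathbf{L}}P/\fa$ is identified $P$-linearly with $\xi$, where $P$ acts on $L_*$ and $L_*^0$ through $\phi_Ni_N$.}
\item[v.] \emph{The image of the resulting map $H_0(C_N)\to L^0_0$ contains $aL^0_0$.}
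\end{description}
\emph{Then $L^0_0$ is free over $R^0$, say of rank $\mu$. There are $R$-linear maps $R^\mu\to L_0\to R^\mu$ whose composite, reduced to $R^0$, is $a^2$ times an invertible matrix.}

\emph{Proof.} Replace the complexes by minimal complexes of free modules. After passing to a subsequence, their ranks are independent of $N$; choose bases. Let $e_1,\dots,e_\mu$ be the basis of the degree zero term of $C^0_N$. By v there are cycles $x_{N,j}$ of $C_N$ with image $ae_j$ in $L^0_0$.

The differentials, maps and cycles are now matrices, as are the homotopies which witness the identities among them. Lift all these matrices to $P$. By compactness we may assume that they converge, and that $i_N$ and $\phi_N$ converge to surjections $i$ and $\phi$. We pass to further subsequences in the same way for the finitely many extra homotopies below. Since $\mathfrak{b}_N\subset\fm_P^N$, the limits are minimal complexes $C_\infty,C^0_\infty$ over $P$, cycles $x_j$, and maps $\xi_\infty,\xi_\infty^\dagger,\iota,\iota^0$ satisfying the relations in iii.

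Let $I$ and $I^0$ be the kernels of $P\to R_\infty$ and $P\to R_\infty^0$ defined by $i$. We check the hypotheses of Theorem 2.1.1. Any $f\in I$ is a limit of elements $f_N\in\ker i_N$, because $i_N(f)\to0$ and $i_N$ maps $\fm_P^n$ onto $\fm_{R_\infty}^n$. The analogous statement holds for $I^0$.

Take $f\in I^0$. By ii, $f_N$ kills the cokernel $H_0(C^0_N)$, and $f_N^{c+1}$ is null-homotopic on $C^0_N$. Both statements are matrix identities, so they pass to the limit. Thus $C^0_\infty$ is a resolution of length $c$ of an $R^0_\infty$-module $M$. By the Auslander-Buchsbaum formula over $P$ and over $R_\infty^0$, the module $M$ is free over $R^0_\infty$, with basis the $e_j$.

In the first case of ii, the null-homotopies pass to the limit, and $I$ acts as zero on $C_\infty$. In the second case, the argument just given shows that $C_\infty$ resolves an $R_\infty$-module, and the same conclusion follows.

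Next choose $b\in R\setminus\mathfrak{q}$ killing the kernel and cokernel of $\xi$, and convergent lifts $b_N\in P$ under $\phi_Ni_N$. A fixed power of $b_N$ is null-homotopic on $\mathrm{cone}(\xi_N)\otimes P/\fa$. In the limit, $\mathrm{cone}(\xi_\infty)\otimes P/\fa$ is therefore acyclic at $\mathfrak{p}=(\phi i)^{-1}\mathfrak{q}$. As $\mathfrak{p}\supset\fa$, Nakayama's lemma shows that $\mathrm{cone}(\xi_\infty)$ is acyclic at $\mathfrak{p}$, and hence at $I^0\subset\mathfrak{p}$.

Theorem 2.1.1 now gives chain maps $\lambda_l:C_\infty\to R_\infty$ such that the matrix $G=(\lambda_l(x_j))$ reduces to $(\langle\xi_\infty x_j,\xi_\infty x_l\rangle)$ over $R^0_\infty$.

It remains to descend. Fix $n$. For large $N$, the data at level $N$ agree with the limit data modulo the $n$-th powers of the maximal ideals. So $L^0_0/\fm_R^nL^0_0\simeq M\otimes_{\phi}R^0/\fm_{R^0}^n$, and $\xi_\infty x_j=ae_j$ in this module. Since $n$ is arbitrary, $L^0_0$ is free, and $\phi(G)$ reduces over $R^0$ to $a^2(\langle e_j,e_l\rangle)$.

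Likewise $\phi\lambda_l$ defines a chain map $C_N\otimes P/\fa\to R/\fm_R^n$. The induced map $L_0\to R/\fm_R^n$ is $P$-linear, hence $R$-linear. Together with the classes of the $x_{N,j}$, these maps factor $\phi(G)\bmod\fm_R^n$ through $L_0/\fm_R^nL_0$. Such factorizations form an inverse system of nonempty finite sets, and any element of its limit proves the theorem. $\square$

\section{Modularity lifting}

\subsection{The complexes}

For a prime $v$, let $\varpi_v$ be a uniformizer and $q_v$ the order of the residue field $k_v$. Frobenius elements are arithmetic, and correspond to uniformizers under class field theory. We view $\psi$ as a Hecke character, trivial at infinity, and write $\psi_v=\psi(\varpi_v)$ for $v\nmid\fn$. Put
\[
F_N=F\bigl(\zeta_{p^N},(\cO_F^\times)^{1/p^N}\bigr).
\]

A \emph{Taylor-Wiles set} of level $N$ is a finite set $Q$ of primes $w\nmid p\fn$, disjoint from $\Sigma$, which split completely in $F_N$ and for which $\rb(\Frob_w)$ has distinct eigenvalues $\alpha_w,\beta_w$. Let $\Delta_w$ be the quotient of $k_w^\times$ of order $p^N$, and let $\Lambda=\cO[\prod_w\Delta_w]$. Locally at $w$, any deformation of $\rb$ is a sum of two characters. Define $R_{\Sigma,Q}$ like $R_\Sigma$, but allow the character lifting $\alpha_w$ to be ramified through $\Delta_w$. This character makes $R_{\Sigma,Q}$ a $\Lambda$-algebra, with $R_{\Sigma,Q}\otimes_\Lambda\cO=R_\Sigma$.

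Put $\mathfrak{N}=\fn\prod_{v\in\Sigma}v^2\prod_{w\in Q}w$. Let $K\subset\GL_2(\widehat{\cO}_F)$ be the group of matrices $\kappa$ with $\kappa_{21}\equiv0\bmod\mathfrak{N}$. Let $\theta(\kappa)\in\Lambda^\times$ be the product of $\psi((\kappa_{22})_\fn)$ and the images of $\kappa_{22}/\kappa_{11}$ in the $\Delta_w$. Let $\mathcal{U}$ be the $\Lambda$-module generated by symbols $[g]$, for $g\in\GL_2(\mathbf{A}_F^f)$, with relations
\[
[gz\kappa]=\psi(z)\theta(\kappa)[g]\qquad(z\text{ central},\ \kappa\in K).
\]
The group $\Gamma\subset\mathrm{PGL}_2(F)$ of elements with totally positive determinant acts on $\mathcal{U}$. It also acts on the product $X$ of $s-r$ hyperbolic planes and $r$ hyperbolic $3$-spaces. The complex $C_\bullet(X)\otimes_\Gamma\mathcal{U}$ computes the homology of a rank one local system on an oriented orbifold $Y$ of dimension $2s+r$. Since $\zeta_p+\zeta_p^{-1}\notin F$, all stabilizers have order prime to $p$, so this complex is perfect over $\Lambda$.

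For $\ell\nmid p\mathfrak{N}$, and for $v\in\Sigma\cup Q$ with $v^n\|\mathfrak{N}$, set
\[
T_\ell[g]=[g\mat100{\varpi_\ell}]+\sum_{b\in k_\ell}[g\mat{\varpi_\ell}b01],\qquad
U_v[g]=\sum_{b\in k_v}[g\mat10{b\varpi_v^n}{\varpi_v}].
\]
Let $\mathscr{T}$ be the polynomial $\Lambda$-algebra on these operators. Let $\fm$ be the kernel of the map $\mathscr{T}\to k$ given by $T_\ell\mapsto\tr\rb(\Frob_\ell)$, $U_v\mapsto0$ for $v\in\Sigma$, and $U_w\mapsto\alpha_w$ for $w\in Q$. Define
\[
C_{\Sigma,Q}=(C_\bullet(X)\otimes_\Gamma\mathcal{U})_\fm.
\]
This is canonically a direct summand of the unlocalized complex in $\mathbf{D}(\mathscr{T})$. Maps between different levels are localized using the inclusions and projections of these summands. We omit $Q$ when it is empty. Then $H_\Sigma=H_s(C_\Sigma)$, and $\mathbf{T}_\Sigma$ is the $\cO$-algebra generated by the $T_\ell$ on $H_*(C_\Sigma)$. The assertion $(\mathrm{V}_\Sigma)$ concerns $C_\Sigma\otimes^{\mathbf{L}}k$.

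\textbf{Conjecture 3.1.1.} \emph{For all $\Sigma$ and $Q$ there is a $\Lambda$-algebra map $R_{\Sigma,Q}\to\mathrm{End}_{\mathscr{T}}H_*(C_{\Sigma,Q})$ which sends the trace of $\Frob_\ell$ to $T_\ell$ for every $\ell\nmid p\mathfrak{N}$.}

\textbf{Conjecture 3.1.2.} \emph{The same holds with target $\mathrm{End}_{\mathbf{D}(\mathscr{T})}(C_{\Sigma,Q})$.}

The second form is stronger than the form with target $\mathrm{End}_{\mathbf{D}(\Lambda)}$ considered in \cite{KT}. It is what an action of the derived deformation ring \cite{GV} on the complex, extending the Hecke action, would give. By the theorems of Carayol and Chebotarev, $R_{\Sigma,Q}$ is topologically generated by the traces of $\Frob_\ell$ for $\ell$ outside any finite set. So either conjecture yields the surjection $\phi_\Sigma$.

\emph{Duality.} Let $\omega=\mat01{-\nu}0$, where $\nu$ is the product of powers of the $\varpi_v$ generating $\mathfrak{N}$. Since $\theta(\kappa)\theta(\omega^{-1}\kappa\omega)=\psi(\det\kappa)$, there is a $\Gamma$-invariant $\Lambda$-bilinear pairing on $\mathcal{U}$ with
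\[
([g],[g\omega])=\psi(\det g\omega),
\]
and with $[g]$ orthogonal to all other cosets. The operators $T_\ell$ and $U_v$ are self-adjoint. The pairing induces an isomorphism
\begin{equation}\label{dual}
C_{\Sigma,Q}\simeq\RHom_\Lambda(C_{\Sigma,Q},\Lambda)[2s+r]\qquad\text{in }\mathbf{D}(\mathscr{T}).
\end{equation}
To see the Hecke linearity, take a $\Gamma$-equivariant soft flat resolution $\mathcal{F}$ of $\cO$ on $X$. Consider the map
\[
H^0_c(X,\mathcal{F})\otimes_\Gamma\mathcal{U}\to\mathrm{Hom}_{\Lambda[\Gamma]}(\mathcal{U},H^0(X,\mathcal{F})\otimes\Lambda),\quad
f\otimes u\mapsto\Bigl(u'\mapsto\sum_{\gamma\in\Gamma}(\gamma u,u')\gamma f\Bigr),
\]
where sections are taken termwise. It is $\mathscr{T}$-linear, and compatible with adjoint pairs of maps between different levels. Up to the automorphism $\omega$ of $Y$, it is the natural map from compactly supported cohomology to cohomology. Its cone is the cohomology of the Borel-Serre boundary, whose mod $p$ eigensystems are sums of two characters (see \cite[\S4]{NT}). So the cone vanishes at $\fm$, which proves (\ref{dual}). For the same reason, homology and Borel-Moore homology agree at $\fm$. By \cite{Har}, $H_*(C_\Sigma)[1/p]$ is cuspidal and lies in degrees $[s,d]$.

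\emph{Change of level.} Let $v\in\Sigma\cup Q$ with $v^n\|\mathfrak{N}$. For $0\leq i\leq n$, the map $\pi_i[g]=[g\mat100{\varpi_v^i}]$ removes $v$ from the level. If $v\in Q$, we first take coinvariants under $\Delta_v$. A coset at $v$ is a chain of lattices $M_i=g_v(\cO_{F_v}\oplus\varpi_v^i\cO_{F_v})$, and $\pi_i$ picks out $M_i$. Counting sublattices gives
\begin{equation}\label{piU}
\pi_iU_v=q_v\pi_{i+1}\quad(i<n),\qquad\pi_nU_v=T_v\pi_n-\psi_v\pi_{n-1}.
\end{equation}
For $v\in\Sigma$ put $\xi_v=\psi_v\pi_0-T_v\pi_1+q_v\pi_2$. Let $\xi=\prod_{v\in\Sigma}\xi_v:C_{\Sigma,Q}\to C_{\emptyset,Q}$, and let $\xi^\dagger$ be its adjoint.

\textbf{Lemma 3.1.3.} \emph{We have $\xi_vU_v=0$, and}
\[
\xi\xi^\dagger=\prod_{v\in\Sigma}(1-q_v)\bigl(T_v^2-(1+q_v)^2\psi_v\bigr).
\]

\emph{Proof.} The first claim follows from (\ref{piU}). It gives $U_v\xi_v^\dagger=0$, so localizing at $U_v=0$ does not change the composite $\xi\xi^\dagger$. By the adjoint of (\ref{piU}), $\pi_1^\dagger$ and $\pi_2^\dagger$ land in the image of $U_v$. Thus $\xi_v\xi_v^\dagger=\psi_v\xi_v\pi_0^\dagger$. The map $\pi_0^\dagger$ sends a lattice to the sum of the chains ending in it, so
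\[
\pi_0\pi_0^\dagger=\psi_v^{-2}\bigl(T_v^2-(q_v+1)\psi_v\bigr),\quad\pi_1\pi_0^\dagger=q_v\psi_v^{-1}T_v,\quad\pi_2\pi_0^\dagger=q_v(q_v+1).
\]
Substituting gives the formula. $\square$

\textbf{Lemma 3.1.4.} \emph{The maps $\pi_0$ at the primes of $Q$ induce a quasi-isomorphism $C_{\Sigma,Q}\otimes^{\mathbf{L}}_\Lambda\cO\to C_\Sigma$.}

\emph{Proof.} It is enough to work with mod $p$ homology and to remove one prime $w$ at a time. As $q_w=1$ in $k$, the operator $\sigma=\pi_0^*\pi_0-1$ is an involution, where $\pi_0^*$ is the transfer. The map $\pi_0$ identifies the $\sigma$-coinvariants with the homology at the lower level. We have $U_w=\sigma\omega_w$, where $\omega_w(M_0,M_1)=(M_1,\varpi_wM_0)$ has square $\psi_w$. Hence $\sigma U_w\sigma=\psi_wU_w^{-1}$.

By (\ref{piU}), $T_w\pi_0=\pi_0(U_w+\psi_wU_w^{-1})$. The generalized $(\alpha_w+\beta_w)$-eigenspace of $U_w+\psi_wU_w^{-1}$ is the sum of the generalized $\alpha_w$- and $\beta_w$-eigenspaces of $U_w$. The involution $\sigma$ exchanges these two, so either maps isomorphically onto the coinvariants of their sum. $\square$

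\subsection{Toric cycles}

Nothing in this subsection depends on the conjectures. Write $\delta(x)=\mat x001$, and let $F^\times_+$ be the group of totally positive elements. For $g\in\GL_2(\mathbf{A}_F^f)$, let $E_g$ be the group of $x\in F_+^\times$ such that $\delta(x)$ preserves the line $\Lambda[g]$. It is a subgroup of finite index in $\cO_F^\times$. Call $g$ \emph{admissible} if $\delta(E_g)$ fixes $[g]$, and in that case form the formal sum
\[
\{g\}=\sum_{x\in F_+^\times/E_g}[\delta(x)g].
\]
Let $\mathcal{S}_{\Sigma,Q}$ be the module of $\delta(F_+^\times)$-invariant formal sums of symbols which are supported on finitely many orbits. The module $\mathcal{S}=\mathcal{S}_{\emptyset,\emptyset}$ is spanned by the sums $\{g\}$.

Let $X_0\simeq\mathbf{R}^s\subset X$ be the product of the geodesics from $0$ to $\infty$. By the unit theorem, $E_g\backslash X_0$ is a compact torus times a line. Its map $x\mapsto(x,g)$ to $Y$ is proper, both ends going to cusps. An element of $\mathcal{S}_{\Sigma,Q}$ is a section of the local system along finitely many such cycles. We obtain
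\[
z:\mathcal{S}_{\Sigma,Q}\to H_s^{\mathrm{BM}}(Y)\to H_s(C_{\Sigma,Q}).
\]
The disjoint union of the cycles at a higher level is the pullback of the union at a lower level. So the first arrow commutes with pullback and pushforward, and hence with the Hecke operators and the $\pi_i$. We define $Z=z(\mathcal{S})$, a Hecke submodule of $H$.

For $v\nmid p\fn$ we define an operator at level $\fn$ by
\[
J_v[g]=[g\mat100{\varpi_v}]\qquad\text{when $g_v$ is upper triangular.}
\]
This is well defined by the Iwasawa decomposition: it moves a vertex of the tree one step towards the end $\infty$. It is finite-to-one on cosets and commutes with every $\delta(x)$, so it acts on $\mathcal{S}$. It commutes with the operators at all other primes.

\textbf{Lemma 3.2.1.} \emph{Let $\lambda:\mathcal{S}\to k$ be a nonzero linear map such that $\lambda T_\ell=\tr\rb(\Frob_\ell)\lambda$ for almost all $\ell$. Let $v\nmid p\fn$, and let $f\in k[t]$ have $f(0)\neq0$. Then $\lambda\circ f(J_v)\neq0$.}

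\emph{Proof.} Suppose $\lambda f(J_v)=0$. Since $k$ is finite, $f$ divides $t^e-1$ for some $e\geq1$, so $\lambda J_v^e=\lambda$. We may take $\psi_v^e=1$. A high power of $J_v$ carries any coset to one which is diagonal at $v$. So there is an admissible $g$ with $g_v$ diagonal and $\lambda\{g\}\neq0$. For every admissible $g'$ with $g'_v$ diagonal we have $J_v^e\{g'\}=\{\delta(\varpi_v^{-e})g'\}$, and therefore
\begin{equation}\label{per}
\lambda\{\delta(x)g'\}=\lambda\{g'\}\qquad\text{for }x\in F_v^\times\text{ with }e\mid v(x).
\end{equation}

Choose an ideal $\mathfrak{f}\subset\fn$ prime to $v$ such that the group $V$ of unit ideles congruent to $1$ modulo $\mathfrak{f}$ satisfies $g^{-1}\delta(V)g\subset\ker\theta$. Choose $u\in F_+^\times$, congruent to $1$ modulo $\mathfrak{f}$, which generates a positive power of $v^e$. Choose $N$ with $p^N\nmid v(u)$. Let $F'$ be the compositum of $F_N$ and the narrow ray class field modulo $\mathfrak{f}$, and let $F''=F'(u^{1/p^N})$.

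There is $\sigma\in G_{F''}$ with $\tr\rb(\sigma)\neq2$. Indeed, $\det\rb$ is trivial on $G_{F''}$, so otherwise $\rb(G_{F''})$ would be a $p$-group. As $F''$ is a $p$-extension of an abelian extension of $F$, the commutator subgroup of $\rb(G_F)$ would then be a $p$-group. This contradicts absolute irreducibility.

Now $F''/F'$ is ramified above $v$, while $F'$ and $\rb$ are unramified there. Multiply $\sigma$ by an inertia element at $v$ which is nontrivial on $F''$, and apply the Chebotarev theorem. We get infinitely many primes $\ell$ such that
\begin{itemize}
\item $\ell$ splits completely in $F'$,
\item $u$ is not a $p^N$-th power modulo $\ell$,
\item $\tr\rb(\Frob_\ell)\neq2$.
\end{itemize}
Take such an $\ell\nmid pv\mathfrak{f}$ for which $\lambda T_\ell=\tr\rb(\Frob_\ell)\lambda$ and $g_\ell\in\GL_2(\cO_{F_\ell})$. We may assume $g_\ell=1$.

Put $g_b=g\mat{\varpi_\ell}b01$. For $x$ in $V$ or in $E_g$ we have $[\delta(x)g_b]=[g_{xb}]$. Since $\varpi_\ell\in F_+^\times V$, we also have $\psi_\ell=1$ and $\{\delta(\varpi_\ell^{\pm1})g\}=\{g\}$. Thus
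\[
T_\ell\{g\}=2\{g\}+\sum_{b\in k_\ell^\times/E_g}\{g_b\}.
\]
The idele $u$ is the product of its component $u_v$ and an element of $V$. Hence $\{g_b\}=\{\delta(u)g_b\}=\{\delta(u_v)g_{ub}\}$, and (\ref{per}) gives $\lambda\{g_b\}=\lambda\{g_{ub}\}$. All units are $p^N$-th powers modulo $\ell$, and $u$ is not. So the order of $u$ in $k_\ell^\times/E_g$ is divisible by $p$, and $\lambda$ kills the sum over $b$. We conclude that $(\tr\rb(\Frob_\ell)-2)\lambda\{g\}=0$, a contradiction. $\square$

\textbf{Theorem 3.2.2.} \emph{For every $\Sigma$ and every Taylor-Wiles set $Q$, the $\mathbf{T}_\emptyset$-module generated by the image of}
\[
H_s(C_{\Sigma,Q})\xrightarrow{\pi_0}H_\Sigma\xrightarrow{\xi}H
\]
\emph{contains $Z$.}

\emph{Proof.} For $w\in Q$, let $\tilde\alpha_w,\tilde\beta_w\in\mathbf{T}_\emptyset$ be the roots of $t^2-T_wt+q_w\psi_w$ lifting $\alpha_w,\beta_w$. By (\ref{piU}), the map $\xi_w=q_w\pi_1-\tilde\beta_w\pi_0$ satisfies $\xi_wU_w=\tilde\alpha_w\xi_w$. The same identity with the roots exchanged shows that $q_w\pi_1-\tilde\alpha_w\pi_0$ vanishes on the summand where $U_w\equiv\alpha_w$. On that summand, therefore, $\xi_w=(\tilde\alpha_w-\tilde\beta_w)\pi_0$. It follows that $\prod_{v\in\Sigma\cup Q}\xi_v$, as a map from $H_s^{\mathrm{BM}}(Y)$ to $H$, factors through $H_s(C_{\Sigma,Q})$, where it is a unit times the map in the theorem.

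Let $g$ be admissible at level $\fn$. We may take $g_v$ upper triangular for all $v\in\Sigma\cup Q$. For $x\in E_g$, the matrix $g_v^{-1}\delta(x)g_v$ is then integral and upper triangular, with diagonal $(x,1)$. Moreover $x$ is trivial in each $\Delta_w$, because $w$ splits in $F_N$. So $g$ is admissible at level $\mathfrak{N}$, with the same group $E_g$. The image in $H$ of its class at that level is
\[
\prod_{v\in\Sigma}(\psi_v-T_vJ_v+q_vJ_v^2)\prod_{w\in Q}(q_wJ_w-\tilde\beta_w)\,\{g\},
\]
where the $J$'s are applied before $z$ and the coefficients after.

These elements lie in $Z$. If they did not generate it, there would be a nonzero $\mathbf{T}_\emptyset$-linear map $Z\to k$ killing them all. Its composite $\lambda$ with $z$ would satisfy $\lambda\circ\prod_{v\in\Sigma\cup Q}f_v(J_v)=0$, for polynomials $f_v$ with $f_v(0)\neq0$. This contradicts Lemma 3.2.1, applied to one factor at a time. $\square$

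\textbf{Proposition 3.2.3.} \emph{The group $H/Z$ is finite. There is an integer $B$, depending only on $F$ and $\fn$, such that if $p\nmid B$, then $Z=H$, $H[1/p]\neq0$, and $(\mathrm{V}_\emptyset)$ holds.}

\emph{Proof.} Embed $\cO$ in $\mathbf{C}$. If $H/Z$ is infinite, some nonzero cuspidal cohomology class $\varphi$ of degree $s$ kills $Z$. Since $Z$ is Hecke stable, we may suppose that $\varphi$ belongs to a single cuspidal representation $\Pi$. Let $\mathcal{P}_\varphi(g)$ be the integral of $\varphi$ over $E\backslash X_0\times\{g\}$, divided by $[\cO_F^\times:E]$, for any small subgroup $E$ of finite index. This vanishes by assumption if $g$ is admissible, and automatically otherwise.

Decompose $\varphi=\sum\varphi_\varepsilon$ according to the signs $\varepsilon$ at the real places. The functions $\mathcal{P}_{\varphi_\varepsilon}$ transform under $\delta(F^\times)$ by distinct characters, so each is zero. Fix $\varepsilon$ with $\varphi_\varepsilon\neq0$. As $\Pi_f$ is irreducible, the periods of all classes of sign $\varepsilon$ in $\Pi$ vanish, at every level.

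Let $\chi$ be a finite order Hecke character of sign $\varepsilon$. The integral of the periods against $\chi$ is the Hecke zeta integral of $\Pi\otimes\chi$ at the central point, and its archimedean factor is nonzero (\cite[\S7]{Hid}, \cite[\S4]{BSW}). So $L(\frac12,\Pi\otimes\chi)=0$ for all such $\chi$. But a cuspidal representation of $\GL_2$ over any number field has a finite order twist, of any prescribed sign, with nonzero central value; see \cite{Roh}, or apply \cite{FH} to a twist which is not self-dual. Thus $H/Z$ is finite.

There are finitely many totally even ray class characters $\psi$ modulo $\fn$. Take $B$ divisible by their orders and by the orders of all finite subgroups of $\Gamma$. For each $\psi$, the local system at level $\fn$ and the classes $\{g\}$ are defined over $\mathbf{Z}[\psi,1/B]$. Over this ring, the total homology is finitely generated, and so is the quotient of $H_s^{\mathrm{BM}}$ by the toric classes. Enlarge $B$ so that both are torsion-free. For $p\nmid B$, the modules $H_*(C_\emptyset)$ and $H/Z$ are direct summands of their base changes to $\cO$, so they are torsion-free too. This gives $Z=H$ and $(\mathrm{V}_\emptyset)$. Finally $H_*(C_\emptyset)\neq0$ by assumption, and a cusp form contributing to it contributes in degree $s$. $\square$

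\subsection{Deformation rings}

Let $S$ be the union of $\Sigma$ and the primes dividing $p\fn$. For $v\in S$, let $R_v$ be the local lifting ring with determinant $\epsilon\psi$ and with the condition imposed in the introduction. For $v|\fn$, minimality means that the inertia invariants are a free direct summand of rank one if $\rb^{I_v}\neq0$. Otherwise it is no condition, and the problem is unobstructed. The ring $R_v$ is a power series ring over $\cO$ in $3$ variables if $v|\fn$, and in $3+[F_v:\mathbf{Q}_p]$ variables if $v|p$ \cite[\S2.4]{CHT}.

For $v\in\Sigma$, let $R_v^0$ be the unramified quotient of $R_v$. It is a power series ring in $3$ variables, carrying a universal Frobenius matrix $\Phi_v$.

\textbf{Lemma 3.3.1.} \emph{The ring $\widehat\bigotimes_{v\in\Sigma}R_v$ is a complete intersection of the same dimension as $\widehat\bigotimes_{v\in\Sigma}R^0_v$. A congruence element is}
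\[
\eta=\prod_{v\in\Sigma}(1-q_v)\bigl((\tr\Phi_v)^2-(1+q_v)^2\psi_v\bigr).
\]

\emph{Proof.} A lift at $v$ is given by $\Phi_v$ and an element $\tau$ of the formal group of $\mathrm{SL}_2$ with $\Phi_v\tau\Phi_v^{-1}\tau^{-q_v}=1$. So
\[
R_v=R_v^0[[X_1,X_2,X_3]]/(f_1,f_2,f_3),\qquad f_j=\textstyle\sum_l f_{jl}X_l,
\]
where $(f_{jl})$ reduces modulo the $X_l$ to $\mathrm{Ad}\,\Phi_v-q_v$ acting on $\mathfrak{sl}_2$. By \cite[Theorem 2.5]{Sho}, $R_v$ is $\cO$-flat of relative dimension $3$; fixing the determinant is harmless since $p$ is odd. Hence the $f_j$, for all $v$ together, form a regular sequence. The annihilator of the ideal of all the $X_l$ is then generated by the product of the determinants $\det(f_{jl})$ \cite[Corollary 2.3.10]{BH}. Since $\det\Phi_v=q_v\psi_v$,
\[
\det(\mathrm{Ad}\,\Phi_v-q_v)=(1-q_v)\bigl((1+q_v)^2-\psi_v^{-1}(\tr\Phi_v)^2\bigr).\qquad\square
\]

Put $W=\ad(1)$ and $h=\dim_kH^1(G_{F,S},W)$. Let $R^\square_{\Sigma,Q}\simeq R_{\Sigma,Q}[[y_1,\dots,y_{4|S|-1}]]$ be the deformation ring framed at $S$.

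\textbf{Lemma 3.3.2.} \emph{For each $N$ there is a Taylor-Wiles set $Q_N$ of level $N$ and cardinality $h$ such that $R^\square_{\Sigma,Q_N}$ is topologically generated over $\widehat\bigotimes_{v\in S}R_v$ by $h+|S|-1-d-r$ elements.}

\emph{Proof.} The usual argument (\cite[Theorem 2.49]{DDT}, \cite[Proposition 3.2.5]{Kis}) gives $h$ primes $w\notin S$ with $q_w\equiv1\bmod p^N$ and distinct Frobenius eigenvalues, such that $H^1(G_{F,S},W)\to\bigoplus_wH^1(F_w,W)$ is injective. It applies to any $F$, and the exception at $p=5$ does not occur because then $[F(\zeta_5):F]=4$. For any such primes, the Greenberg-Wiles formula gives the stated number of generators, the archimedean term being $\sum_{v|\infty}\dim H^0(F_v,\ad)=d+r$. We must arrange that the primes split in $F_N$.

Cocycles representing a basis of $H^1(G_{F,S},W)$, together with $\rb$ and $\overline\epsilon$, define a homomorphism
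\[
\Theta:G_F\to W^h\rtimes(\GL_2(k)\times k^\times).
\]
The injectivity above and the eigenvalues depend only on the elements $\Theta(\Frob_w)$. Let $G_1\supset G_2$ be the images of $G_{F(\zeta_{p^N})}$ and $G_{F_N}$. By the Chebotarev theorem, it suffices to show that $\Theta(\Frob_w)\in G_2$.

By Kummer theory, $G_1/G_2$ is an abelian $p$-group on which $G_F$ acts through $\epsilon$. The representation $\ad$ has no trivial constituent: it has no invariants, and if it is reducible then $\rb$ is dihedral and $\ad$ is semisimple. So $G_1\cap W^h$ maps trivially to $G_1/G_2$. Since $\rb(\Frob_w)$ has order prime to $p$, the $p$-part of $\Theta(\Frob_w)$ lies in $G_1\cap W^h\subset G_2$. Its prime-to-$p$ part lies in $G_2$ as well. $\square$

\subsection{Proofs of the theorems}

\emph{Proof of Theorem 1.3.} We apply Theorem 2.2.1 with
\[
R=R_\Sigma,\quad R^0=R_\emptyset,\quad L_n=H_{s+n}(C_\Sigma),\quad L^0_n=H_{s+n}(C_\emptyset).
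\]
The map $\xi$ is $R$-linear, since it commutes with almost all $T_\ell$.

Let $\mathfrak{q}$ be a prime in the support of $H[1/p]$. By strong multiplicity one, the cuspidal representations $\Pi$ contributing to $(L_*)_\mathfrak{q}$ already occur at level $\fn$. For $v\in\Sigma$, the operator $U_v$ on the vectors of level $v^2$ in $\Pi_v$ has characteristic polynomial $t(t^2-T_vt+q_v\psi_v)$. Exactly one of its roots is a nonunit. So $(L_*)_\mathfrak{q}$ and $(L^0_*)_\mathfrak{q}$ have the same dimension. Since $\Pi_v$ is infinite-dimensional, $T_v^2\neq(1+q_v)^2\psi_v$ on it. By Lemma 3.1.3, $\xi$ is surjective at $\mathfrak{q}$, and hence an isomorphism there.

Let $R_\infty$ be the power series ring in $h+|S|-1-d-r$ variables over $\widehat\bigotimes_{v\in S}R_v$. Define $R_\infty^0$ by replacing $R_v$ with $R_v^0$ for $v\in\Sigma$. Both rings have dimension $h+4|S|-r$, and Lemma 3.3.1 gives the congruence element $\eta\neq0$. Let $m$ be twice the embedding dimension of $R_\infty$, and put
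\[
P=\cO[[\mathbf{Z}_p^h]][[y_1,\dots,y_{4|S|-1},t_1,\dots,t_m]].
\]
Then $c=\dim P-\dim R_\infty=r+m$. Let $\fa$ be generated by the $y_j$ and the augmentation ideal of $\cO[[\mathbf{Z}_p^h]]$.

Fix $N$, and take $Q=Q_N$ from Lemma 3.3.2. Choosing generators of the $\Delta_w$ makes $P_N=\Lambda[[y,t]]$ a quotient of $P$ by an ideal contained in $\fa\cap\fm_P^N$. Choose a surjection $\sigma_N:R_\infty\to R_{\Sigma,Q}[[y]]$ of algebras over $\widehat\bigotimes R_v$, and let $\phi_N$ be its composite with the projection to $R_\Sigma$.

Choose $\tau_1,\dots,\tau_{m/2}\in\fm$, polynomials in the $T_\ell$ with $\ell\nmid p\mathfrak{N}$, such that the corresponding polynomials in traces topologically generate $R_{\Sigma,Q}$. Put $\tau_j=0$ for $j>m/2$. Then $t_j\mapsto\tau_j$ defines a surjection $P\to R_{\Sigma,Q}[[y]]$. Lift it through $\sigma_N$ to a map $i_N:P\to R_\infty$. We make $i_N$ surjective by sending the last $m/2$ variables to elements of $\ker\sigma_N$ which span its image in the cotangent space. Letting $t_j$ act by $\tau_j$, set
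\[
C_N=C_{\Sigma,Q}[-s]\otimes_{\Lambda[t]}P_N,\qquad C^0_N=C_{\emptyset,Q}[-s]\otimes_{\Lambda[t]}P_N,
\]
with the maps induced by $\xi$ and $\xi^\dagger$. The base change is flat, and the $\tau_j$ are topologically nilpotent on homology. So $H_n(C_N)=H_{s+n}(C_{\Sigma,Q})[[y]]$, and likewise for $C_N^0$.

We now verify the five conditions. A complex $C$ of $\Lambda[t]$-modules is resolved by the Koszul complex of the elements $t_j\otimes1-1\otimes t_j$ on $\Lambda[t]\otimes_\Lambda C$. If $C$ is perfect over $\Lambda$, it is therefore perfect over $\Lambda[t]$, and there is a natural isomorphism
\begin{equation}\label{kos}
\RHom_\Lambda(C,\Lambda)\simeq\RHom_{\Lambda[t]}(C,\Lambda[t])[m].
\end{equation}

\textbf{i.} The complex $C_N\otimes^{\mathbf{L}}k$ is the Koszul complex of the $\tau_j$ on $C_{\Sigma,Q}[-s]\otimes^{\mathbf{L}}_\Lambda k$. By Lemma 3.1.4 the latter has the homology of $C_\Sigma[-s]\otimes^{\mathbf{L}}k$. This gives bounds independent of $N$, and gives the interval $[0,r+m]$ under $(\mathrm{V}_\Sigma)$. The same applies to $C_N^0$, using $(\mathrm{V}_\emptyset)$.

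\textbf{ii.} The statements about homology follow from Conjecture 3.1.1. Under Conjecture 3.1.2, the image of $R_{\Sigma,Q}$ in $\mathrm{End}_{\mathbf{D}(\mathscr{T})}(C_{\Sigma,Q})$ is Noetherian and is finite over $\cO$ modulo a nilpotent ideal. So it is finite over $\cO$. The kernel of the map from $\Lambda[[t]]$ to this image is therefore generated by polynomials which act as zero on $C_{\Sigma,Q}$ in $\mathbf{D}(\Lambda[t])$. Hence $\ker(P\to R_{\Sigma,Q}[[y]])$, which contains $\ker i_N$, acts as zero on $C_N$.

\textbf{iii.} The dualities come from (\ref{dual}) and (\ref{kos}), and $\xi^\dagger$ is adjoint to $\xi$ by definition. Lemmas 3.1.3 and 3.3.1 give $\xi\xi^\dagger=\eta$ on homology, since $\tr\Phi_v$ acts on $H_*(C_N^0)$ as $T_v$.

\textbf{iv.} This is Lemma 3.1.4.

\textbf{v.} The image of $H_s(C_{\Sigma,Q})$ in $H$ is stable under almost all $T_\ell$, so it is an $R_\emptyset$-submodule. By Theorem 3.2.2 it contains $Z$, and $Z\supset aH$.

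We conclude that $H$ is free over $R_\emptyset$, of some rank $\mu\geq1$. We also obtain maps $R_\Sigma^\mu\to H_\Sigma\to R_\Sigma^\mu$ whose composite $G$ reduces to $a^2$ times an invertible matrix over $R_\emptyset$. The ideal $\ker\phi_\Sigma$ kills $H_\Sigma$, so it kills every entry of $G$, and some linear combination of the entries lifts $a^2$. If $Z=H$ we take $a=1$. Then $G$ is invertible, so $R_\Sigma^\mu$ is a direct summand of $H_\Sigma$ and $\ker\phi_\Sigma=0$. $\square$

\emph{Proof of Theorem 1.1.} Combine Theorem 1.3 with Proposition 3.2.3. $\square$

\emph{Proof of Corollary 1.2.} Let $\fn$ be the conductor of $E$. For large $p$, the representation $\rb=E[p]\otimes k$ is finite flat above $p$, has conductor $\fn$, and has image $\GL_2(\mathbf{F}_p)$ \cite{Ser2}. We claim that also $H^0(F_v,\ad(1))=0$ for each $v|\fn$ and large $p$. If the reduction is potentially multiplicative, the inertia invariants are a line on which Frobenius acts by $q_v^2$. If it is potentially good, a fixed power of Frobenius has eigenvalues which are the reductions of fixed algebraic numbers different from $1$. This proves the claim.

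So our standing hypotheses hold, and $R_v$ is the full lifting ring with determinant $\epsilon$ for each $v|\fn$. A lift as in the corollary has finite image, so it defines a point of some $R_\Sigma$. Theorem 1.1 applies. $\square$

\end{document}
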